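\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill $\Box$}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\e{{\rm e}}
\def\T{\mathcal{T}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Planar forest fires with a fireproof period are not critical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Drossel--Schwabl forest fire model on the square lattice, in which a site that has just burnt remains fireproof during an arbitrarily short time $\delta>0$. We let the lightning rate tend to $0$ and the size of the system to $\infty$, at arbitrary relative speeds. We show that in every local limit, in equilibrium as well as from the bare lattice, fires occur at a discrete set of random times common to the whole plane. At each of these times there is a unique infinite cluster, which has positive density and burns. Moreover, any limit of the equilibrium laws is either the full forest or has long-range order. In particular, the model does not organize itself into a state with fractal fires and decaying correlations.
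\end{abstract}

\section{Introduction}

The forest fire model of Drossel and Schwabl \cite{DS} is one of the standard candidates for self-organized criticality. Bertoin \cite{Be} studied a relative of it on Cayley trees, in which fires are stopped by fireproof barriers and nothing grows back. In this work we return to the plane and to regrowth, and we let the fires themselves create barriers, for a short time only.

Each site of the torus $(\Z/n\Z)^2$ is either a tree, bare, or fireproof. Seeds fall on each site at unit rate, and a bare site that receives a seed becomes a tree. Lightning strikes each site at rate $\lambda>0$. When it strikes a tree, the whole nearest-neighbor cluster of trees containing it burns at once; this cluster is called a fire. The sites of a fire are fireproof during a time $\delta$, after which they are bare. The original model corresponds to $\delta=0$. We take $0<\delta\leq1$, the upper bound serving only to keep the constants numerical.

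The central question is whether the equilibrium state becomes critical as $\lambda\to0$. Simulations for $\delta=0$ first suggested a critical state with fires of fractal dimension about $1.96$ \cite{CDS}. Larger simulations then indicated that the observed scaling laws are transient \cite{G2,PJ}, and Grassberger \cite{G2} conjectured that the density of trees tends to the percolation threshold. A competing picture is that of large homogeneous patches, each of which fills up with trees and then burns as a whole \cite{G1,HP,SDCS}.

Self-organized criticality has been proved on the complete graph by R\'ath and T\'oth \cite{RT}. The model on $\Z$ has been analyzed by van den Berg and J\'arai \cite{BJ}, and for general regrowth times by Bressaud and Fournier \cite{BF}. In the plane, Kiss, Manolescu and Sidoravicius \cite{KMS} proved a conjecture of van den Berg and Brouwer \cite{BB1,BB2}, which implies that the process started from the bare lattice in which clusters burn as soon as they become infinite does not exist. See \cite{BN,LN} for finer descriptions. These planar results rest on a comparison with near-critical Bernoulli percolation, and in the presence of regrowth they concern times close to the critical one. We know of no published theorem on the limit $\lambda\to0$ of a planar forest fire with regrowth at large times or in equilibrium. A refractory time was considered non-rigorously by Chan, Krapivsky and Redner \cite{CKR}, who found synchronization in a model where a burnt patch grows back all at once. Here the sites grow back independently.

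We answer the question in the negative for every $\delta>0$, with no assumption on the equilibrium state. Our first result is that, as $\lambda\to0$ and $n\to\infty$, a fixed box is visited on average by at most two fires during a time $\delta$, however large the box. It follows that fires are two-dimensional and that correlations do not decay, unless the density of trees tends to $1$. The estimate is uniform in $\delta$, so it remains informative when $\delta$ tends slowly to $0$ with $\lambda$. Our second result describes all the local limits of the process and confirms the picture of patches. Each limit is an iteration of the self-destructive percolation of \cite{BB1}: the unique infinite cluster is removed at a discrete set of random times, which is independent of the seeds.

The argument uses no estimate on critical percolation. Fires which occur within a time $\delta$ are disjoint, and the plane can accommodate many large disjoint connected sets only when they are filaments. We show that the dynamics do not produce filaments. The disjointness fails for $\delta=0$, and we do not settle that case. Nor do we decide whether the density of trees can tend to $1$, a question raised for $\delta=0$ in \cite{BB2}.

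Section 2 contains the two estimates just mentioned, one probabilistic and one geometric. The bound on the frequency of fires and its consequences for the equilibrium are established in Section 3. The local limits are the subject of Section 4.

\section{Preliminaries on clusters in the plane}

Seeds and lightning strikes are given by independent Poisson processes, and we consider two regimes. In the first, all sites are bare at time $0$; by convention they are also bare at negative times, when no seed or lightning falls. The second is the equilibrium, which is constructed as follows from Poisson processes on the whole time line. Suppose that no lightning occurs during $[u,u+2]$, that every site receives a seed during $(u+1,u+2]$, and that exactly one lightning occurs during $(u+2,u+3]$. Then this lightning burns the entire torus, whatever the state at time $u$. Almost surely this happens for arbitrarily negative integers $u$. So there is a unique stationary process, and its state at time $t$ is a function of the seeds and strikes up to time $t$.

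In both regimes the law of the process is invariant under the translations of the torus. We write $\eta_t$ for the set of trees at time $t$ and $\Lambda_R=\{-R,\ldots,R\}^2$. When convenient, we extend configurations periodically to $\Z^2$.

\subsection{Absence of filaments}

For a set of sites $\omega$, let $B_i$ denote the set of sites joined to the origin by a path in $\omega$ with at most $i$ steps (so $B_i=\emptyset$ if $0\notin\omega$). Put $S_0=B_0$ and $S_i=B_i\setminus B_{i-1}$. Given integers $j,K\geq1$, we say that $\omega$ has a $(j,K)$-\emph{filament} if
$$S_j\neq\emptyset\qquad\hbox{and}\qquad |B_j|\leq Kj\,.$$

\begin{lemma}\label{L1}
There is a numerical constant $C_0$ such that, in both regimes, for all $\lambda>0$, $t\in\R$, $j,K\geq1$ and $n\geq5j$,
$$\P\big(\eta_u\hbox{ has a $(j,K)$-filament for some }u\in[t,t+1]\big)\leq 20j^2\exp\big(-j\e^{-C_0K^6}\big)\,.$$
\end{lemma}

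\proof Set
$$r=16K\,,\qquad a=520Kr^2+\ln(5r^2)\,,\qquad A=r(a+1)\,,\qquad p=\big(1+\e^{8r^2A}\big)^{-1}.$$
Since $r^2A=O(K^6)$, we may choose $C_0$ such that $p/2\geq\e^{-C_0K^6}$ and such that the statement is trivial for $j<16r$. So we assume $j\geq16r$. We shall prove that for every fixed time $t$ and every fixed site $y$,
\begin{equation}\label{E1}
\P\big(\eta_t\cup\{y\}\hbox{ has a $(j,K)$-filament}\big)\leq 2\e^{-pj/2}\,.
\end{equation}
This suffices. Indeed, the ball $B_j$ of $\eta_u$ changes only when a tree is born in $\Lambda_j$, or when the cluster of the origin burns, and in the latter case it becomes empty. So if there is a filament during $[t,t+1]$, then either there is one in $\eta_t=\eta_t\cup\{0\}$, or there is a seed at some $(y,u)\in\Lambda_j\times(t,t+1]$ such that $\eta_{u-}\cup\{y\}$ has one. By the compensation formula and (\ref{E1}), this has probability at most $2(1+|\Lambda_j|)\e^{-pj/2}\leq20j^2\e^{-pj/2}$.

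From now on $B_i$ and $S_i$ refer to $\eta_t\cup\{y\}$. A tree of $\eta_t$ is called \emph{old} if it has been a tree throughout $[t-A,t]$, and \emph{young} otherwise. A level $i\geq1$ is called \emph{fragile} if $|S_{i-1}|\leq2r^2$ and $S_i$ is a non-empty set of young trees which does not contain $y$. Let $X$ be the number of fragile levels.

We first show that $X$ has a geometric tail. Take a set $S$ of young trees, and erase, at each $x\in S$, the seed that gave birth to the present tree and all the later seeds up to time $t$. We claim that the only effect up to time $t$ is that each $x\in S$ stays bare from that birth onwards. This follows by induction over the finitely many seeds and strikes of $(t-A,t]$. The erased trees survive until time $t$ in the original process, so none of them is struck or belongs to a fire. Hence each fire of the original process is also a cluster of the modified one, and the two processes have the same fires.

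Suppose that $X\geq k+1$ and let $i$ be the $(k+1)$-th fragile level. Apply this operation to $S=S_i$. Afterwards, the cluster of the origin is the former ball $H=B_{i-1}$, and it has exactly $k$ fragile levels. The set $H$ determines its last layer $S_{i-1}$, so it determines the space-time region
$$W=\{\hbox{neighbors of sites of }S_{i-1}\}\times(t-A,t]\,.$$
This region contains all the erased seeds, and its intensity $|W|$ is at most $8r^2A$. Write $\Pi$ for the set of seeds. The multivariate Mecke formula (\cite{LP}, Theorem 4.4) gives, for any event $E$,
$$\E\Big(\sum_{\Xi\subseteq\Pi\cap W}{\bf 1}\{E\hbox{ occurs when $\Xi$ is erased}\}\Big)=\sum_{l\geq0}\frac{|W|^l}{l!}\,\P(E)=\e^{|W|}\,\P(E)\,.$$
Therefore
$$\P(X\geq k+1,\ B_{i-1}=H)\leq\e^{8r^2A}\,\P(X=k,\hbox{ the cluster of the origin is }H)\,.$$
Summing over $H$, we get $\P(X\geq k+1)\leq\e^{8r^2A}\P(X=k)$, that is $\P(X\geq k+1)\leq(1-p)\P(X\geq k)$. So
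\begin{equation}\label{E2}
\P(X\geq j/2)\leq\e^{-pj/2}\,.
\end{equation}

We next show that an old tree typically lies in a thick part of its cluster. (In the first regime with $t<A$ there are no old trees, and this step is not needed.) Let $\Delta(x)$ be the $\ell^1$-ball of radius $r$ centered at $x$, so that $2r^2<|\Delta(x)|\leq5r^2$. Put $u_d=t-A+d(a+1)$ for $0\leq d\leq r$. Call $x$ \emph{slow} if, for some $1\leq d\leq r$, some site at $\ell^1$-distance $d$ from $x$ receives no seed during $(u_{d-1}+1,u_d]$.

If a site is a tree throughout $[u_{d-1},t]$, then none of its neighbors burns during $(u_{d-1},t]$. So none of them is fireproof during $(u_{d-1}+1,t]$, and a neighbor which receives a seed during $(u_{d-1}+1,u_d]$ is a tree throughout $[u_d,t]$. By induction on $d$,
\begin{equation}\label{E3}
\hbox{if $x$ is old and not slow, then }\Delta(x)\subseteq\eta_t\,.
\end{equation}

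A site is slow with probability at most $5r^2\e^{-a}=\e^{-520Kr^2}$, and these events are independent for sites at mutual $\ell^1$-distances greater than $2r$. From $j/8$ sites one can extract at least $j/(104r^2)$ sites with this separation. There are at most $11^l$ connected sets of $l$ sites containing the origin. Hence there are at most $\e^{4Kj}$ ways to choose such a set with $l\leq Kj$ together with one of its subsets, and
\begin{equation}\label{E4}
\P\big(|B_j|\leq Kj\hbox{ and $B_j$ contains at least $j/8$ slow sites}\big)\leq\e^{4Kj}\e^{-5Kj}\leq\e^{-j}\,.
\end{equation}

Finally, suppose that there is a filament. Call a level $i\in\{r+1,\ldots,j-r\}$ \emph{narrow} if $|S_{i-r}|+\cdots+|S_{i+r}|\leq2r^2$. At most $(2r+1)Kj/(2r^2)\leq j/8$ levels in this range are not narrow, so at least $3j/4$ are narrow. If $x\in S_i$ and $\Delta(x)\subseteq\eta_t$, then $\Delta(x)\subseteq S_{i-r}\cup\cdots\cup S_{i+r}$ and $i$ is not narrow. By (\ref{E3}), a narrow level is thus fragile unless it contains $y$ or a slow site. Outside the event in (\ref{E4}) we get $X\geq3j/4-1-j/8\geq j/2$. Now (\ref{E1}) follows from (\ref{E2}) and (\ref{E4}). \QED

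\subsection{Disjoint connected sets}

Burton and Keane \cite{BK} observed that planarity severely restricts the infinite clusters of a translation invariant percolation on $\Z^2$. In particular there are at most two one-ended clusters; see Theorem 1.2 of Garcia-Sanchez \cite{GS}. We need a quantitative statement of this kind, which also applies to finite sets, and we derive it from Euler's formula.

Let $\mathcal F$ be a random family of pairwise disjoint, non-empty, connected subsets of $\Z^2$, whose law is translation invariant. Fix integers $j,K\geq1$. A site $x$ is called \emph{thin} if it belongs to a member $F(x)$ of $\mathcal F$, and the ball of radius $j$ around $x$ for the graph distance of $F(x)$ has at most $Kj$ sites. Set
$$\gamma=\P(0\hbox{ is thin})\,,\qquad\beta=\E\big(1/|F(0)|\big)\,,$$
where $1/|F(0)|=0$ when $F(0)$ is infinite or does not exist.

\begin{lemma}\label{L2}
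For every $R\geq1$, the number $N_R$ of members of $\mathcal F$ which meet $\Lambda_R$ satisfies
$$\E(N_R)\leq2+35\,|\Lambda_R|\,\big(K^{-1}+j\gamma+j^2\beta\big)\,.$$
\end{lemma}

\proof Let $Q=\Lambda_L$, where $L$ will tend to $\infty$ with the other parameters fixed. Let $\mathcal G$ be the family of the connected components of the sets $F\cap Q$, for $F\in\mathcal F$. A member of $\mathcal G$ either belongs to $\mathcal F$ or touches the boundary of $Q$, so
$$\E(|\mathcal G|)\leq\beta|Q|+O(L)\,.$$

We start by building a sparse skeleton in each $G\in\mathcal G$. Distances and balls in $G$ refer to its own graph metric. Let $Z_0(G)$ be the set of sites of $G$ whose ball of radius $j$ has at most $Kj$ sites. Let $Z_1(G)$ be a maximal subset of $G\setminus Z_0(G)$ with mutual distances greater than $2j$. The balls of radius $j$ centered in $Z_1(G)$ are disjoint, hence
$$\sum_G|Z_1(G)|\leq\frac{|Q|}{Kj}\,,\qquad\hbox{while}\qquad\E\Big(\sum_G|Z_0(G)|\Big)\leq\gamma|Q|+O(L)\,.$$
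Every site of $G$ is within distance $2j$ of $Z(G)=Z_0(G)\cup Z_1(G)$. As $G$ is connected, so is the graph on $Z(G)$ that joins points at distance at most $4j+1$. Following a spanning tree of this graph, we obtain a connected set $T_G$ with $Z(G)\subseteq T_G\subseteq G$ and $|T_G|\leq5j|Z(G)|$. Thus
$$\E\Big(\sum_G|T_G|\Big)\leq5\big(K^{-1}+j\gamma\big)|Q|+O(L)\,.$$

Next let $M=2R+2j+1$, and pick $v$ uniformly in $\{1,\ldots,M\}^2$, independently of $\mathcal F$. Call \emph{boxes} the sets $z+\Lambda_R$, with $z\in v+M\Z^2$, which are contained in $Q$. A path with at most $2j$ steps cannot meet two boxes. Let $b$ be the number of boxes, and $s$ the number of sites of $\bigcup_GT_G$ that lie in boxes. Then
$$\E(b)=M^{-2}|Q|+O(L)\,,\qquad\E(s)\leq M^{-2}|\Lambda_R|\;\E\Big(\sum_G|T_G|\Big)\,.$$

Remove the boxes from $G$, and call \emph{pieces} the remaining connected components which meet $T_G$. Removing one site from a subgraph of $\Z^2$ increases its number of components by at most $3$. Applying this to the sets $T_G$, we see that there are at most $|\mathcal G|+3s$ pieces in total.

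Suppose that a box meets $G$ but not $T_G$. There is a path in $G$ with at most $2j$ steps from this box to $T_G$. After its last visit to the box, the path avoids all the boxes, so the box is adjacent to a piece of $G$. On the other hand, there are at most $s$ pairs formed by a box and a set $T_G$ that meets it. Consider then the simple bipartite graph in which a box and a piece are joined when they are adjacent in $\Z^2$. It has at least $\sum_BN(B)-s$ edges, where $N(B)$ is the number of members of $\mathcal F$ that meet the box $B$.

The boxes and the pieces are pairwise disjoint connected sets, so this graph is a minor of $\Z^2$, and therefore planar. A simple planar bipartite graph has at most twice as many edges as vertices, whence
$$\sum_BN(B)\leq2b+2|\mathcal G|+7s\,.$$
The left-hand side has expectation $\E(b)\E(N_R)$. Dividing by $\E(b)$ and letting $L\to\infty$, we obtain
$$\E(N_R)\leq2+2M^2\beta+35|\Lambda_R|\big(K^{-1}+j\gamma\big)\,.$$
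We conclude by noting that $M\leq2j(2R+1)$. \QED

\section{Frequency of fires and long-range order}

For a time interval $I$, we write $N_R(I)$ for the number of fires which occur during $I$ and meet $\Lambda_R$. We assume $n\geq3$ and $\lambda\leq1/2$, and set
$$m=\min(n,1/\lambda)\,.$$

\begin{theorem}\label{T1}
There is a numerical constant $C$ such that, in both regimes, for all $\delta\in(0,1]$, $t\in\R$ and $R\geq1$,
$$\E\big(N_R((t,t+\delta])\big)\leq2+\frac{CR^2}{(\ln m)^{1/6}}\,.$$
\end{theorem}

\proof A site which burns at time $u$ is fireproof until time $u+\delta$, so the fires that occur during $(t,t+\delta]$ are pairwise disjoint. In particular there are at most $|\Lambda_R|$ of them that meet $\Lambda_R$, and we may assume that $m$ is larger than any given numerical constant.

Extend each of these fires periodically to $\Z^2$, and let $\mathcal F$ be the family of the connected components of the sets so obtained. Lemma \ref{L2} applies to $\mathcal F$, and $N_R((t,t+\delta])\leq N_R$. A member of $\mathcal F$ is at least as large as the fire from which it comes. By translation invariance, $\beta$ is thus at most $n^{-2}$ times the mean number of fires during $(t,t+\delta]$, so $\beta\leq\lambda$.

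Take $j=\lfloor m^{1/4}\rfloor$, so that $n\geq5j$, and let $K$ be the largest integer with $\e^{C_0K^6}\leq\sqrt j$. Then $K$ is of order $(\ln m)^{1/6}$. If the origin is thin, then either $|F(0)|\leq Kj$, which has probability at most $Kj\beta$, or the forest had a $(j,K)$-filament just before the origin burnt. Lemma \ref{L1} gives
$$\gamma\leq Kj\lambda+20j^2\e^{-\sqrt j}\,.$$
Since $j^2\lambda\leq m^{-1/2}$, both $j\gamma$ and $j^2\beta$ are $O(1/K)$, and the claim follows from Lemma \ref{L2}. \QED

\medskip

We now work in equilibrium. Let $\rho=\P(0\in\eta_0)$ be the density of trees, $\mathcal C$ the cluster of the origin in $\eta_0$, and
$$D_R(t)=|\eta_t\cap\Lambda_R|/|\Lambda_R|\,.$$
A cluster burns at a rate proportional to its size, so a typical fire through the origin has the law of $\mathcal C$ biased by $|\mathcal C|$. The first assertion below says that such a fire fills a positive fraction of a box, unless $\rho$ is close to $1$.

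\begin{corollary}\label{C1}
There is a numerical constant $c>0$ such that the following holds in equilibrium, for $1\leq R\leq c(\ln m)^{1/12}$.

\noindent{\rm(i)} We have
$$\frac{\E\big(|\mathcal C|\,|\mathcal C\cap\Lambda_{2R}|\big)}{\E(|\mathcal C|)}\geq\frac{\delta(1-\rho)}6\,|\Lambda_R|\,.$$

\noindent{\rm(ii)} If moreover $R^2\geq200\,\delta^{-1}(1-\rho)^{-3}$, then
$${\rm Var}(D_R(0))\geq10^{-4}\,\delta^2(1-\rho)^3\,.$$
\end{corollary}

\proof Choose $c$ so small that $4R<n$ and that the bound in Theorem \ref{T1} is at most $3$. By stationarity, the fires that meet $\Lambda_R$ then occur at mean rate at most $3/\delta$. Let $\varphi=\lambda\E(|\mathcal C|)$ be the mean rate at which a given site burns. A site is fireproof with probability $\delta\varphi$. It is bare with probability $\varphi$, since births balance burnings. Hence
$$\varphi=\frac{1-\rho}{1+\delta}\geq\frac{1-\rho}2\,.$$

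(i) Summing over the fires $F$ of a unit time interval, we have
$$\E\sum_F|F\cap\Lambda_R|=\varphi|\Lambda_R|\,,\qquad
\E\sum_F|F\cap\Lambda_R|^2\leq|\Lambda_R|\,\lambda\,\E\big(|\mathcal C|\,|\mathcal C\cap\Lambda_{2R}|\big)\,.$$
The mean number of non-zero terms is at most $3/\delta$. By the Cauchy--Schwarz inequality, $\lambda\E(|\mathcal C|\,|\mathcal C\cap\Lambda_{2R}|)\geq\delta\varphi^2|\Lambda_R|/3$, and it remains to divide by $\varphi$.

(ii) Put $h=\delta\varphi/9$. Let $J|\Lambda_R|$ and $Y|\Lambda_R|$ be respectively the number of burnings and the number of seeds at the sites of $\Lambda_R$ during $(0,h]$. Then $D_R(0)-D_R(h)\geq J-Y$, and
$$\E(J)=\varphi h\,,\qquad\P(J>0)\leq3h/\delta=\varphi/3\,,\qquad\E(|Y-h|)\leq\sqrt{h/|\Lambda_R|}\,.$$
Our assumption on $R$ gives $|\Lambda_R|\geq81/(\delta\varphi^3)$, so the last quantity is at most $\varphi h/3$. Therefore
$$\E\big((D_R(0)-D_R(h)){\bf 1}_{\{J>0\}}\big)\geq\varphi h-h\,\P(J>0)-\E(|Y-h|)\geq\varphi h/3\,.$$
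By the Cauchy--Schwarz inequality and stationarity, the square of the left-hand side is at most $4{\rm Var}(D_R(0))\,\varphi/3$. Hence ${\rm Var}(D_R(0))\geq\varphi h^2/12=\delta^2\varphi^3/972$, which yields the claim. \QED

\begin{corollary}\label{C2}
Fix $\delta$, and let $\eta\in\{0,1\}^{\Z^2}$ be a weak limit of equilibrium configurations of trees along a sequence with $\lambda\to0$ and $n\to\infty$. Write $\rho=\P(\eta(0)=1)$. Then either $\rho=1$, or the law of $\eta$ is not ergodic under translations and
$$\limsup_{|x|\to\infty}{\rm Cov}(\eta(0),\eta(x))\geq10^{-4}\,\delta^2(1-\rho)^3>0\,.$$
\end{corollary}

\proof If $\rho<1$, then Corollary \ref{C1}(ii) passes to the limit for every sufficiently large fixed $R$. So the average of $\eta$ over $\Lambda_R$ has variance at least $10^{-4}\delta^2(1-\rho)^3$ for all large $R$. This rules out ergodicity. Since the variance is the average of the covariances over pairs of sites of $\Lambda_R$, it also gives the stated bound. \QED

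\medskip

\noindent{\bf Remark.} Corollary \ref{C1} allows $\delta$ to depend on $\lambda$. Suppose that a family of equilibria with $m\to\infty$ satisfies a uniform bound $|{\rm Cov}(\eta_0(0),\eta_0(x))|\leq C'|x|^{-\alpha}$ for some $\alpha>0$, where $|x|$ is the distance on the torus. Taking $R$ of order $(\ln m)^{1/12}$ in (ii), we see that $\delta(1-\rho)=O((\ln m)^{-\kappa})$ for some $\kappa>0$. Thus even a fireproof period as short as $1/\ln\ln m$ is incompatible with a power-law decay of correlations at a density bounded away from $1$.

\section{Giant fires in the local limit}

In this section $\delta$ is fixed, and we consider, in either regime, a sequence of systems with $\lambda_k\to0$ and $n_k\to\infty$. For $x\in\Z^2$, let $\Pi_x^k$ be the set of times at which $x$ receives a seed, and $\Phi_x^k$ the set of times at which it burns. We view these sets as counting measures on $\R$, with the vague topology. The points of $\Phi_x^k$ are at least $\delta$ apart, so the sequence $(\Pi_x^k,\Phi_x^k)_{x\in\Z^2}$ is tight for the product topology. We call \emph{local limit} any subsequential limit in law $(\Pi_x,\Phi_x)_{x\in\Z^2}$. Its law is translation invariant, and the $\Pi_x$ are independent Poisson processes.

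The trees are recovered by the same rule as in a finite system. Namely $x\in\eta_t$ if and only if $\Pi_x$ has a point in $(\ell+\delta,t]$, where $\ell\in[-\infty,t]$ is the supremum of $\Phi_x\cap(-\infty,t]$. We write
$$\T=\bigcup_{x\in\Z^2}\Phi_x\,,\qquad F_t=\{x\in\Z^2:t\in\Phi_x\}$$
for the set of fire times and for the set of sites that burn at time $t$. In a self-organized critical state one would expect $\T$ to be dense and each $F_t$ to have density zero. Our main result shows that neither happens.

\begin{theorem}\label{T2}
Every local limit has the following properties.

\noindent{\rm(i)} Almost surely, every closed interval of length $\delta$ contains at most two points of $\T$.

\noindent{\rm(ii)} The seeds are independent of $\T$. More precisely, for every $s\in\R$, the seeds that fall after time $s$ are independent of the pair formed by $\T$ and the history of the process before time $s$.

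\noindent{\rm(iii)} Almost surely, for every $t\in\T$, the configuration $\eta_{t-}$ has a unique infinite cluster. This cluster is equal to $F_t$ and has positive density.
\end{theorem}

In particular, when one starts from the bare lattice, $\T$ is a possibly finite or empty sequence $t_1<t_2<\cdots$. Given this sequence, the limit is the explicit process in which trees grow from independent Poisson seeds, and the infinite cluster is burnt at times $t_1,t_2,\ldots$ and left fireproof for a time $\delta$.

The rest of this section is devoted to the proof. By Skorokhod's theorem, we may assume that the convergence holds almost surely, jointly with that of the lightning processes to the empty process. Then, for large $k$, a given bounded region of space-time contains no lightning.

Let $\mathcal I$ be the $\sigma$-field of the translation invariant events of the limit; note that $\T$ is $\mathcal I$-measurable. Let $\mathcal P_s$ be the $\sigma$-field generated by the restrictions of all the $\Pi_x$ and $\Phi_x$ to $(-\infty,s)$.

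\begin{lemma}\label{L3}
The set $\T$ is a.s.\ locally finite. For every $s$, the seeds that fall after time $s$ are independent of $\mathcal P_s\vee\mathcal I$.
\end{lemma}

\proof Let $I$ be an open interval of length $\delta$. The number of points of $I\cap\bigcup_{x\in\Lambda_R}\Phi_x$ is at most the lower limit of the variables $N_R(I)$ of the finite systems. By Fatou's lemma and Theorem \ref{T1}, its mean is at most $2$. Letting $R\to\infty$ gives $\E(|\T\cap I|)\leq2$.

In a finite system, the seeds after time $s$ are independent of the past. This passes to the limit, so they are independent of $\mathcal P_s$. Let $U$ and $Z$ be bounded variables, measurable for $\mathcal P_s$ and $\mathcal I$ respectively. Let $V$ be a bounded centered function of the seeds that fall after time $s$ on finitely many sites. Write $U_x$ and $V_x$ for the translates of $U$ and $V$ by $x$. By invariance,
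$$\E(UVZ)=\E\Big(Z\,|\Lambda_L|^{-1}\sum_{x\in\Lambda_L}U_xV_x\Big)\,.$$
When $|x-y|$ is large enough, $\E(U_xV_xU_yV_y)=\E(U_xU_y)\E(V_xV_y)=0$. So the average tends to $0$ in $L^2$ as $L\to\infty$, and $\E(UVZ)=0$. We conclude by a monotone class argument. \QED

\medskip

Letting $s\to-\infty$, we see that the seeds are independent of $\T$. So a.s.\ no seed falls at a time that belongs to $\T$ or to $\T+\delta$. The rule defining the trees is then continuous in the following sense, where $\eta^k$ denotes the forest of the $k$-th system. Almost surely, for every finite box $\Lambda$ and every time $u$ which is neither in $\T$ nor the time of a seed in $\Lambda$,
\begin{equation}\label{E5}
\eta^k_u\cap\Lambda=\eta_u\cap\Lambda\qquad\hbox{for all large }k\,.
\end{equation}
Indeed, the last burning time of a site before $u$ converges, possibly to $-\infty$, and no seed of that site lies at an endpoint of the limiting interval $(\ell+\delta,u]$.

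\begin{lemma}\label{L4}
Almost surely, for every $t\in\T$, the set $F_t$ is a non-empty union of infinite clusters of $\eta_{t-}$.
\end{lemma}

\proof Fix $t\in\T$ and a box $\Lambda$. Choose $\varepsilon>0$ such that $I=[t-\varepsilon,t+\varepsilon]$ contains no other point of $\T$ and no time of a seed in $\Lambda$. For large $k$, the $k$-th system has neither seeds nor lightning in $\Lambda\times I$. By (\ref{E5}), its set of trees in $\Lambda$ at time $t-\varepsilon$ is $\eta_{t-}\cap\Lambda$, and the sites of $\Lambda$ that it burns during $I$ are those of $F_t\cap\Lambda$.

No tree is born in $\Lambda$ during $I$. So these burnt sites are in $\eta_{t-}$, and each connected component of $\eta_{t-}\cap\Lambda$ burns either entirely or not at all. A component which does not touch the boundary of $\Lambda$ is a whole cluster and is not struck, so it does not burn. As $\Lambda$ is arbitrary, the claim follows. \QED

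\medskip

For rational $s$, let $\tau_s$ be the first point of $\T$ after $s$. This variable is $\mathcal I$-measurable, and every point of $\T$ is of this form. For $t\in\T$, let $M_t$ be the number of infinite clusters of $\eta_{t-}$.

\begin{lemma}\label{L5}
Almost surely, $M_t+|\T\cap[t-\delta,t)|\leq2$ for every $t\in\T$.
\end{lemma}

\proof Fix a rational $s$ and an integer $T\geq1$, and write $\tau=\tau_s$. Let $E\in\mathcal I$ be the event that $|\tau|\leq T$ and that the inequality fails at $t=\tau$. Suppose that $\P(E)>0$.

On $E$, let $\mathcal F$ consist of the infinite clusters of $\eta_{\tau-}$ and of the clusters burnt at the times of $\T\cap[\tau-\delta,\tau)$. A site which burns at such a time is not a tree again before time $\tau$, so these sets are pairwise disjoint. By Lemma \ref{L4}, they are infinite and there are at least three of them. The conditional law of $\mathcal F$ given $E$ is translation invariant, and has $\beta=0$.

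If the origin is thin, then $\eta_{u-}$ has a $(j,K)$-filament for some $u\in[-T-1,T]$. By (\ref{E5}), applied at a time slightly before $u$, all the systems with $k$ large have such a filament at some time in $[-T-2,T]$. Fatou's lemma and Lemma \ref{L1} give
$$\gamma\leq\frac{2T+2}{\P(E)}\;20j^2\exp\big(-j\e^{-C_0K^6}\big)\,.$$
We apply Lemma \ref{L2} and let first $j\to\infty$, then $K\to\infty$. This gives $\E(N_R\mid E)\leq2$ for every $R$. But $N_R$ increases to $|\mathcal F|\geq3$ as $R\to\infty$, a contradiction. \QED

\medskip

\noindent{\bf Proof of Theorem \ref{T2}:}\hskip10pt
Assertion (ii) is contained in Lemma \ref{L3}. By Lemma \ref{L4}, $M_t\geq1$ for $t\in\T$. So Lemma \ref{L5} yields (i). It also shows that $M_t\leq2$, and that $M_t=1$ when $\T$ meets $[t-\delta,t)$.

If $\T$ does not meet $[t-\delta,t)$, then $t=\tau_s$ for a rational $s$ such that $\T\cap[s-\delta,s]=\emptyset$. In the first regime $t>0$, and we take $s>0$. We fix such an $s$ and work on the invariant event
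$$\{\tau_s<\infty\,,\ \T\cap[s-\delta,s]=\emptyset\}\,,$$
where we can use the argument of Newman and Schulman \cite{NS}. No site burns or is fireproof during $[s,\tau_s)$. So $\eta_{\tau_s-}$ is the union of $\eta_{s-}$ and of the sites which receive a seed during $(s,\tau_s)$. By Lemma \ref{L3}, conditionally on $\mathcal P_s\vee\mathcal I$, the latter form a Bernoulli percolation with parameter $1-\e^{-(\tau_s-s)}>0$.

The variable $M_{\tau_s}$ is $\mathcal I$-measurable, so it is a.s.\ constant under this conditional law. If the constant were $2$, some box would meet both infinite clusters with positive conditional probability. Filling this box with trees would show that there is a single infinite cluster with positive conditional probability, a contradiction. Hence $M_t=1$ for every $t\in\T$, and by Lemma \ref{L4} the infinite cluster is $F_t$.

Finally, for rational $s$, let $F=F_{\tau_s}$, with $F=\emptyset$ when $\tau_s=\infty$. This random set is translation invariant in law. By the ergodic theorem, $|F\cap\Lambda_L|/|\Lambda_L|$ converges a.s.\ to $\theta=\P(0\in F\mid\mathcal I)$. For every site $x$ we have $\P(x\in F,\ \theta=0)=0$, so $F$ is a.s.\ empty on the event $\{\theta=0\}$. As $F$ is non-empty when $\tau_s<\infty$, its density is then positive. \QED

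\medskip

\noindent{\bf Remark.} Theorem \ref{T2} does not identify the law of $\T$, which may be empty. Nor does it say whether the infinite cluster is already present strictly before the time at which it burns, and for this reason we make no claim on the tail of the cluster size distribution. Besides these two questions, the main open problem is the case $\delta=0$. Lemmas \ref{L1} and \ref{L2} do not require $\delta>0$. What is missing is a substitute for the disjointness of fires that are close in time.

\begin{thebibliography}{99}

\bibitem{BB1} J. van den Berg and R. Brouwer. Self-destructive percolation. {\it Random Structures Algorithms} {\bf 24} (2004), 480--501.

\bibitem{BB2} J. van den Berg and R. Brouwer. Self-organized forest-fires near the critical time. {\it Comm. Math. Phys.} {\bf 267} (2006), 265--277.

\bibitem{BJ} J. van den Berg and A. A. J\'arai. On the asymptotic density in a one-dimensional self-organized critical forest-fire model. {\it Comm. Math. Phys.} {\bf 253} (2005), 633--644.

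\bibitem{BN} J. van den Berg and P. Nolin. A 2D forest fire process beyond the critical time. arXiv:2210.05642.

\bibitem{Be} J. Bertoin. Fires on trees. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 48} (2012), 909--921.

\bibitem{BF} X. Bressaud and N. Fournier. One-dimensional general forest fire processes. arXiv:1101.0480.

\bibitem{BK} R. M. Burton and M. Keane. Topological and metric properties of infinite clusters in stationary two-dimensional site percolation. {\it Israel J. Math.} {\bf 76} (1991), 299--316.

\bibitem{CKR} K. E. Chan, P. L. Krapivsky and S. Redner. Synchronization and coarsening (without SOC) in a forest-fire model. arXiv:cond-mat/0203356.

\bibitem{CDS} S. Clar, B. Drossel and F. Schwabl. Scaling laws and simulation results for the self-organized critical forest-fire model. {\it Phys. Rev. E} {\bf 50} (1994), 1009.

\bibitem{DS} B. Drossel and F. Schwabl. Self-organized critical forest-fire model. {\it Phys. Rev. Lett.} {\bf 69} (1992), 1629.

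\bibitem{GS} T. Garcia-Sanchez. Topological end structure of invariant percolations on planar graphs. arXiv:2612.14884.

\bibitem{G1} P. Grassberger. On a self-organized critical forest-fire model. {\it J. Phys. A} {\bf 26} (1993), 2081.

\bibitem{G2} P. Grassberger. Critical behaviour of the Drossel--Schwabl forest fire model. {\it New J. Phys.} {\bf 4} (2002), 17.

\bibitem{HP} A. Honecker and I. Peschel. Length scales and power laws in the two-dimensional forest-fire model. {\it Physica A} {\bf 239} (1997), 509.

\bibitem{KMS} D. Kiss, I. Manolescu and V. Sidoravicius. Planar lattices do not recover from forest fires. {\it Ann. Probab.} {\bf 43} (2015), 3216--3238.

\bibitem{LN} W.-K. Lam and P. Nolin. Near-critical avalanches in 2D frozen percolation and forest fires. arXiv:2106.10183.

\bibitem{LP} G. Last and M. Penrose. {\it Lectures on the Poisson Process.} Cambridge University Press, 2017.

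\bibitem{NS} C. M. Newman and L. S. Schulman. Infinite clusters in percolation models. {\it J. Statist. Phys.} {\bf 26} (1981), 613--628.

\bibitem{PJ} G. Pruessner and H. J. Jensen. Broken scaling in the forest fire model. arXiv:cond-mat/0201306.

\bibitem{RT} B. R\'ath and B. T\'oth. Erd\H os--R\'enyi random graphs $+$ forest fires $=$ self-organized criticality. {\it Electron. J. Probab.} {\bf 14} (2009), 1290--1327.

\bibitem{SDCS} K. Schenk, B. Drossel, S. Clar and F. Schwabl. Finite-size effects in the self-organized critical forest-fire model. {\it Eur. Phys. J. B} {\bf 15} (2000), 177.

\end{thebibliography}

\end{document}
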